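\documentclass[11pt,a4paper]{llncs}

\usepackage{fullpage}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{algorithm}
\usepackage{algorithmic}

\newcommand{\Order}{\mathrm{O}}
\newcommand{\Exp}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\Inf}{\mathrm{I}}
\newcommand{\co}[1]{\overline{#1}}

\title{Maximal Independent Set in the Broadcast Congested Clique}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
We study the maximal independent set (MIS) problem in the broadcast congested clique, also known as
the multi-round distributed sketching model. Each of $n$ vertices knows its incident edges and posts
$b$ bits per round on a shared blackboard. For polylogarithmic $b$, Luby's algorithm takes
$\Order(\log n)$ rounds, while the best lower bound, due to Assadi, Kol and Zhang, is
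$\Omega(\log\log n)$. We prove that every randomized protocol with constant success probability needs
$\Omega(\log n/\log(b\log n))$ rounds. For polylogarithmic $b$ this is $\Omega(\log n/\log\log n)$.
The bound is tight whenever $\log^3 n\le b\le n$, so the round complexity in this range is
$\Theta(\log n/\log b)$.

The lower bound already holds for the Erd\H{o}s--R\'enyi graph $G(n,1/\ln n)$.
\end{abstract}

\section{Introduction}
Large graphs are often stored by vertices: every processor holds one adjacency list, and the processors
cooperate by publishing short summaries. Since each edge occurs in two lists, such summaries can be
remarkably effective. A single round of polylogarithmic messages suffices for finding a spanning forest
\cite{agm12}. Symmetry breaking problems, on the other hand, need interaction. This paper determines how
much interaction is needed for finding a maximal independent set (MIS).

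\textbf{MIS in the Broadcast Congested Clique.}
In the broadcast congested clique \cite{dko14}, every vertex of an $n$-vertex graph is a player who knows
its neighbors. In each round, all players simultaneously write at most $b$ bits on a blackboard. The number
$b$ is the \emph{bandwidth}. Luby's algorithm \cite{l86} finds an MIS in this model in $\Order(\log n)$
rounds. Assadi, Kol and Oshman \cite{ako20} showed that one round requires bandwidth $n^{1/2-o(1)}$.
Assadi, Kol and Zhang \cite{akz22} showed that $r$ rounds require bandwidth $\Omega(n^{1/20^{r+1}})$, and
hence that $\Omega(\log\log n)$ rounds are necessary at polylogarithmic bandwidth. To our knowledge,
this is the best multi-round bound to date.

The true tradeoff between rounds and bandwidth is the question posed in \cite{akz22}, and there was good
reason to think that $\log\log n$ could be the answer. Ghaffari et al.\ \cite{ggkmr18} find an MIS in
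$\Order(\log\log n)$ rounds of the unicast congested clique. As observed in \cite{akz22}, their algorithm
also runs on a blackboard if only the \emph{average} message has to be short. Assadi, Kol and Zhang ask
whether the same guarantee can be obtained for every player. We show that it cannot.

\textbf{Summary of Our Results.}
Our main result is that MIS requires $\Omega(\log n/\log(b\log n))$ rounds at bandwidth $b$, even for
randomized protocols with public coins (\textbf{Theorem~\ref{thm:rand}}). Equivalently, $r$ rounds require
bandwidth $n^{\Omega(1/r)}/\log n$. At polylogarithmic bandwidth, this raises the lower bound from
$\Omega(\log\log n)$ to $\Omega(\log n/\log\log n)$ rounds (\textbf{Corollary~\ref{cor:polylog}}). A standard
algorithm achieves bandwidth $\Order(n^{1/r}\log^2n)$, so the round complexity is $\Theta(\log n/\log b)$
for all $\log^3 n\le b\le n$ (\textbf{Theorem~\ref{thm:ub}}).

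For $b=\Order(\log n)$, a factor of $\log\log n$ remains between our bound and Luby's algorithm. We have
not optimized constants, and for small fixed $r$ the exponents of \cite{ako20,akz22} are better than ours.

\textbf{Lower Bound via Sparse Certificates.}
Our proof shares the idea of hidden blocks with Konrad's lower bound for matchings in the simultaneous message model \cite{k15}, which combines
two observations. A short message is shared by so many inputs that these inputs have few edges in common,
and only the common edges can safely be output. Moreover, the input of a party consists of many blocks
that look alike, so the block that matters receives only its proportional share of these edges.

An independent set of size $k$ asserts that $\binom k2$ pairs are non-edges, and so we count the non-edges
that the messages certify. Three difficulties arise.

First, edges are shared and there are many rounds, so a certified pair cannot be charged to one message.
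We apply a counting argument to all vertex sets at once. The result is a directed graph of small
out-degree that accounts for the non-edges known inside a set $R$ after round $i$
(Lemma~\ref{lem:cert}). This graph is determined by the neighborhoods of the vertices \emph{in} $R$ and the
first $i-1$ rounds. A large known independent set is nearly a clique in it, so most of its vertices appear in
the short out-lists of a few sampled members.

Second, such a list is no obstacle in itself, since it may depend on the very edges in question. We need a
short list computed from the neighborhoods of the vertices \emph{outside} a set. To obtain one, we hide many
small blocks in a random partition of the vertices and group them into two sides. Given the edges between
the sides and the first $i-1$ rounds, the two sides make their choices almost independently. If both choices
were unpredictable, they would be joined by an edge. Hence the chosen vertices are predictable in many blocks.
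As a hidden block looks like any other part of the large set in which it is hidden, predictability passes
to a constant fraction of the chosen vertices (Lemma~\ref{lem:step}).

Third, losing a constant fraction in each round would give only $\Omega(\log\log n)$ rounds. We measure progress
by a potential that is superadditive over disjoint sets, which makes the loss additive
(Lemma~\ref{lem:round}). Each round then accounts for $\Order(\log n\cdot\log(b\log n))$ vertices of the
output, whereas every MIS of $G(n,1/\ln n)$ has $\Omega(\log^2n)$ vertices.

Three further ingredients come from elsewhere. The decomposition in Lemma~\ref{lem:cert} adapts the
density-restoring partition of G\"o\"os, Pitassi and Watson \cite{gpw17}. Describing a set through a few of its
members is the fingerprint idea of Kleitman and Winston \cite{kw82}. Our use of the chain rule is similar in
spirit to correlation rounding \cite{rt12}.

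\textbf{Upper Bound.}
The matching protocol runs the greedy algorithm on vertex samples of geometrically increasing density.
Both the algorithm and its degree reduction property are known \cite{acgmw15,ggkmr18}. We only choose the
sampling rates so that every single message is short, and we include the analysis for completeness.

\textbf{Further Related Work.}
For bipartite matching where only one side speaks, so that edges are not shared, Alon et al.\ \cite{anrw15}
proved a bound of $\Omega(\log\log n)$ rounds, which Braverman and Oshman \cite{bo17} raised to
$\Omega(\log n/\log\log n)$. In the semi-streaming model, MIS takes $\Theta(\log\log n)$ passes
\cite{acgmw15,akns24}. Random inputs in the broadcast congested clique were studied by Chen and Grossman
\cite{cg19}, who consider planted cliques in directed graphs. Feige et al.\ \cite{fgnrt20} bound the size of
the cliques that can be found in a random graph with few rounds of edge queries.

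\textbf{Recent Related Work.}
Khoury and Schild \cite{ks26} recently ruled out $o(\log n/\log\log n)$-round MIS algorithms in the LOCAL model.
The two results are incomparable. LOCAL restricts the distance that information travels but not the message
size, and our model does the opposite. Our hard graphs have diameter two with high probability.

\textbf{Outline.}
Section~\ref{sec:prelim} fixes the model and the notation. Section~\ref{sec:dist} describes the input
distribution and constructs the sparse certificates. The lower bound is proved in Section~\ref{sec:lb}, and the
protocol is given in Section~\ref{sec:ub}.

\section{Preliminaries}\label{sec:prelim}
All graphs are simple, the input graph $G$ has vertex set $V=[n]=\{1,\dots,n\}$, and $n$ is sufficiently large.
For $S\subseteq V$, we write $\co S=V\setminus S$, we write $G[S]$ for the induced subgraph, and we write $G_S$
for the list of the neighborhoods of the vertices of $S$. Thus $G_{\co S}$ specifies exactly the pairs that do
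not lie inside $S$.

\noindent\textbf{Protocols.}
A protocol has $r\ge1$ rounds. In each round, every vertex writes $b\ge1$ bits that depend on its identity, its
neighborhood, the earlier rounds, and public and private coins. At the end, a referee outputs a vertex set as a
function of the blackboard and the public coins. The protocol succeeds if this set is an MIS. (A protocol in
which every vertex only learns its own membership is brought into this form by one more round.)

Let $\Pi_i$ be the transcript of the first $i$ rounds, with $\Pi_0$ empty. For a deterministic protocol,
induction on the rounds gives the \emph{consistency property}: $\Pi_i=\pi$ holds if and only if, for every vertex
$v$ and every $j\le i$, the message that $v$ computes from its neighborhood and the first $j-1$ rounds of $\pi$
is the one recorded in $\pi$.

\noindent\textbf{Information Theory.}
Entropy $\Ent$ and mutual information $\Inf$ are measured in nats. Suppose that a random set $S$ is contained in
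a list that is determined by $Y$ and has at most $N$ elements. Writing down the positions of the elements of
$S$, followed by a stop symbol, is a prefix-free code. Hence
\begin{equation}\label{eq:list}
\Ent(S\mid Y)\le(\Exp|S|+1)\ln(N+1).
\end{equation}

\section{Hard Input Distribution}\label{sec:dist}
From here to Theorem~\ref{thm:det}, we fix a deterministic protocol with bandwidth $b$ and $r\le\ln n$ rounds.
Subsection~3.1 states two properties of the input graph as a whole. Subsection~3.2 describes the distribution
of an induced subgraph once some rounds have been played.

\textbf{3.1. Global View.}
The input is $G\sim G(n,p)$, that is, every pair is an edge independently with probability $p$. We set
\[
p=\frac1{\ln n},\qquad k=\Big\lfloor\frac{\ln^2n}2\Big\rfloor,\qquad \eta=\frac p{k^2},\qquad
M=\Big\lceil\frac{3\ln n}{\eta^2}\Big\rceil .
\]
We call a pair of disjoint sets $A,B\subseteq V$ \emph{mixing} if all functions $f:A\to[0,1/M]$ and
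$g:B\to[0,1/M]$ with $\sum_uf(u)\le1$ and $\sum_wg(w)\le1$ satisfy
\[
\sum_{u\in A,\,w\in B:\ uw\in E(G)}f(u)g(w)\ \ge\ p\sum_{u\in A,\,w\in B}f(u)g(w)-\eta .
\]
This property depends only on the edges between $A$ and $B$. The next lemma follows from two union bounds,
given in the appendix.

\begin{lemma}\label{lem:global}
(a) With probability $1-o(1)$, every MIS of $G$ has more than $k$ vertices.
(b) Any fixed pair of disjoint sets $A,B$ is mixing with probability at least $1-n^{-2}$.
\end{lemma}

\textbf{3.2. Local View.}
A \emph{selection} is a function $T$ that assigns to every graph on $V$ one of its independent sets with at most
$k$ vertices, possibly the empty set. We identify $T$ with the random set $T(G)$. Inclusions and set operations
on selections are pointwise. Selections are a tool of the analysis, and the protocol need not be able to
compute them. Let
\[
\beta=rb+3\ln n,\qquad D=4\beta/p .
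\]

\begin{lemma}\label{lem:cert}
For every $R\subseteq V$ and $1\le i\le r$, there is a directed graph $F_R$ on $R$, determined by
$(G_R,\Pi_{i-1})$ and with all out-degrees at most $D$, such that the following holds. For every selection $T$,
the number $u(T)$ of pairs in $T\cap R$ that are not joined by an arc of $F_R$ satisfies
\[
\Exp\,u(T)\le\frac2p\,\Ent(T\mid G_{\co R},\Pi_i)+1 .
\]
\end{lemma}
\begin{proof}
Let $\mu$ be the law of $G[R]$. Let $\mathcal A$ be the set of graphs $x$ on $R$ such that replacing $G[R]$ by
$x$ leaves $\Pi_i$ unchanged. This set is determined by $(G_{\co R},\Pi_i)$, and given these variables, $G[R]$ has
law $\mu(\cdot\mid\mathcal A)$.

The set $\mathcal A$ is also determined by $(G_R,\Pi_{i-1})$. Indeed, the consistency conditions of the vertices
outside $R$ hold for every $x$. Apart from $x$, the conditions of the vertices in $R$ involve only their edges to
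$\co R$, the transcript $\Pi_{i-1}$, and their own messages in round $i$. All of these are functions of
$(G_R,\Pi_{i-1})$.

\textit{Construction.}
For nonempty $W\subseteq R$, a \emph{$W$-fibre} is a set of graphs on $R$ obtained by fixing all pairs that do not
lie inside $W$. For a set $F$ of pairs in $R$, let $\mathcal N_F$ be the set of graphs on $R$ with no edge in $F$.
Start with $\mathcal B=\mathcal A$ and repeat the following until $\mathcal B$ is empty, making all choices by a
fixed rule.
\begin{enumerate}
\item If, for some $W$, there is a $W$-fibre $\mathcal F$ with $0<\mu(\mathcal B\mid\mathcal F)<e^{-\beta|W|}$, then
remove $\mathcal B\cap\mathcal F$ from $\mathcal B$ and call its members \emph{discarded}.
\item Otherwise, choose $F$ to maximize $\mu(\mathcal B\cap\mathcal N_F)(1-p)^{-|F|/2}$. Remove
$\mathcal B\cap\mathcal N_F$ from $\mathcal B$ and call it a \emph{piece} with label $F$.
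\end{enumerate}
Pieces are nonempty because $F=\emptyset$ has positive value, so the process ends.

\textit{Labels are sparse.}
Consider an application of Rule~2 and a nonempty $W\subseteq R$. Let $F_1$ consist of the pairs of $F$ inside $W$,
and let $F_0=F\setminus F_1$. Since Rule~1 did not apply, every $W$-fibre $\mathcal F$ that meets $\mathcal B$
satisfies
\[
\mu(\mathcal B\cap\mathcal F\cap\mathcal N_{F_1})\le(1-p)^{|F_1|}\mu(\mathcal F)
\le(1-p)^{|F_1|}e^{\beta|W|}\mu(\mathcal B\cap\mathcal F).
\]
The set $\mathcal N_{F_0}$ is a union of $W$-fibres. Summing over them gives the second inequality below, and the
maximality of $F$ gives the first:
\[
(1-p)^{|F_1|/2}\mu(\mathcal B\cap\mathcal N_{F_0})\le\mu(\mathcal B\cap\mathcal N_F)
\le(1-p)^{|F_1|}e^{\beta|W|}\mu(\mathcal B\cap\mathcal N_{F_0}).
\]
Hence $|F_1|\le2\beta|W|/p$, and every subgraph of $F$ has a vertex of degree at most $D$. We orient $F$ by
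repeatedly deleting such a vertex and directing its remaining pairs away from it. Let $F_R$ be the oriented label
of the piece containing $G[R]$, and let $F_R$ be empty if $G[R]$ is discarded. As $F_R$ depends only on
$\mathcal A$ and $G[R]$, it is determined by $(G_R,\Pi_{i-1})$.

\textit{Discarding is rare.}
Fix $W$ and the value of $G_{\co W}$. This fixes $G_{\co R}$ and one $W$-fibre. The messages of the vertices in $W$
now determine all of $\Pi_i$, so $\Pi_i$ takes at most $2^{rb|W|}$ values. For each value, Rule~1 is applied to this
fibre at most once, and it removes a set of conditional probability less than $e^{-\beta|W|}$. Therefore $G[R]$ is
discarded with probability at most
\[
\sum_{W\ne\emptyset}2^{rb|W|}e^{-\beta|W|}\le(1+n^{-3})^n-1\le2n^{-2}.
\]

\textit{Pairs outside the label cost entropy.}
Let $Y$ consist of $G_{\co R}$, $\Pi_i$, and the piece containing $G[R]$ (or a symbol for ``discarded''). Consider
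a value $y$ that specifies a piece $\mathcal B\cap\mathcal N_F$. Given $Y=y$, the law of $G[R]$ is $\mu$ conditioned
on this piece. By the maximality of $F$, every set $F'$ of pairs disjoint from $F$ satisfies
$\mu(\mathcal N_{F'}\mid\mathcal B\cap\mathcal N_F)\le(1-p)^{|F'|/2}$. Since $T=S$ implies that $S$ is independent, we
get $\Pr[T=S\mid Y=y]\le e^{-pu(S)/2}$ for every $S$. It follows that
\[
\Ent(T\mid G_{\co R},\Pi_i)\ge\Ent(T\mid Y)\ge\frac p2\,\Exp\big[u(T)\,\mathbf 1_{G[R]\text{ is not discarded}}\big].
\]
Discarded graphs contribute at most $2n^{-2}\binom k2\le1$ to $\Exp\,u(T)$. \qed
\end{proof}

\section{Round Complexity Lower Bound}\label{sec:lb}
We first bound the success probability of the fixed deterministic protocol on $G(n,p)$ (Theorem~\ref{thm:det}).
Fixing the coins then gives the bound for randomized protocols (Theorem~\ref{thm:rand}).

\textit{Deterministic Protocols.}
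Let
\[
\gamma=3+2\ln(2k^2D+k^3M+1),\qquad\lambda=160\gamma,\qquad t=160^2\lambda/p .
\]
Since $k$, $D$ and $M$ are bounded by a polynomial in $b\ln n$, we have $t=\Order(\ln n\cdot\ln(b\ln n))$.
For a selection $C$, a set $U\subseteq V$ and $0\le i\le r$, define
\[
\phi_i(C,U)=\max_{T\subseteq C\cap U}\Big(\Exp|T|-\frac1\lambda\Ent(T\mid G_{\co U},\Pi_i)\Big),
\qquad\Phi_i(C)=\Exp_U\,\phi_i(C,U).
\]
The maximum ranges over selections $T$. In the definition of $\Phi_i$, the set $U$ contains every vertex
independently with probability $1/4$. Informally, $\Phi_i(C)$ counts the vertices of $C\cap U$ that can be described
with $\lambda$ nats each to an observer who has seen $i$ rounds and all pairs not inside $U$.

\begin{lemma}\label{lem:basic}
Let $C$ be a selection. (a) If $T_1,\dots,T_q\subseteq C$ are pairwise disjoint selections, then
$\Phi_i(C)\ge\sum_a\Phi_i(T_a)$. (b) $\Phi_0(C)\le t$.
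\end{lemma}
\begin{proof}
(a) For each $U$, take the union of the maximizers for $\phi_i(T_1,U),\dots,\phi_i(T_q,U)$. It is a selection
contained in $C\cap U$. Sizes add, and conditional entropy is subadditive.

(b) Let $T\subseteq C\cap U$ and $\tau=\Exp|T|$. Given $G_{\co U}$, a set $S\subseteq U$ is independent with
probability $(1-p)^{\binom{|S|}2}$. Hence $\Ent(T\mid G_{\co U})\ge p\,\Exp\binom{|T|}2\ge p\tau(\tau-1)/2$. If
$\tau>t$, this is at least $\lambda\tau$, and $T$ has value at most $0$. Otherwise, its value is at most $t$. \qed
\end{proof}

The next lemma says that the effect of one round can be undone by giving up $\Order(t)$ vertices in expectation.

\begin{lemma}\label{lem:round}
Let $1\le i\le r$, and let $C$ be a selection with $\Phi_{i-1}(C)\le t$. Then there is a selection $C'\subseteq C$
with $\Phi_i(C')\le t$ and $\Exp|C'|\ge\Exp|C|-80t$.
\end{lemma}
\begin{proof}
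Start with $C'=C$. As long as $\Phi_i(C')>t$, there are a set $U^*$ and a selection $T\subseteq C'\cap U^*$ with
$\Exp|T|-\Ent(T\mid G_{\co{U^*}},\Pi_i)/\lambda>t$, and we replace $C'$ by $C'\setminus T$. Every step decreases
$\Exp|C'|$ by at least $t$, so the process ends. The removed selections $T_1,\dots,T_q$ are pairwise disjoint.
Lemma~\ref{lem:step} below gives $\Phi_{i-1}(T_a)\ge\Exp|T_a|/80$ for each $a$. By Lemma~\ref{lem:basic}(a),
$\sum_a\Exp|T_a|\le80\,\Phi_{i-1}(C)\le80t$. \qed
\end{proof}

\begin{lemma}\label{lem:step}
Let $1\le i\le r$, let $U^*\subseteq V$ be fixed, and let $T\subseteq U^*$ be a selection such that
$\tau:=\Exp|T|\ge t$ and $\Ent(T\mid G_{\co{U^*}},\Pi_i)\le\lambda\tau$. Then $\Phi_{i-1}(T)\ge\tau/80$.
\end{lemma}
\begin{proof}
Let $\sigma=\sqrt{\lambda\tau/p}$. Since $\tau\ge t$, we have $\sqrt\tau\le\sigma\le\tau/160$ and $p\tau\ge1$.

\smallskip
\textit{Step 1: Lists computed from inside.}
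Let $Z_0$ contain every vertex independently with probability $p$, independently of $G$, and let $Z=T\cap Z_0$.
By (\ref{eq:list}),
\begin{equation}\label{eq:Z}
\Ent(Z)\le(p\tau+1)\ln(n+1)\le3\tau .
\end{equation}
For $R\subseteq V$, let $L_R$ be the set of out-neighbors of $Z$ in the graph $F_{R\cap U^*}$ of
Lemma~\ref{lem:cert}. Then $|L_R|\le kD$, and $L_R$ is determined by $(R,G_R,\Pi_{i-1},Z)$. Let
$N_R=(T\cap R)\setminus L_R$ be the set of vertices that the list misses. We claim that, for every fixed $R$,
\begin{equation}\label{eq:missed}
\Exp|N_R|\le3\sigma .
\end{equation}
The variable $G_{\co{R\cap U^*}}$ determines $G_{\co{U^*}}$, and $T\cap R=T\cap R\cap U^*$. By Lemma~\ref{lem:cert},
the number $u$ of pairs of $T\cap R$ not joined in $F_{R\cap U^*}$ therefore satisfies
$\Exp\,u\le2\lambda\tau/p+1$. Let $d(w)$ be the number of in-neighbors of $w$ that belong to $T$. Then
$\binom{|N_R|}2\le u+\sum_{w\in N_R}d(w)$. Given $G$, a vertex $w\in T\cap R$ belongs to $N_R$ with probability
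$(1-p)^{d(w)}$, and $d(1-p)^d\le1/p$ for all $d\ge0$. Hence
\[
\Exp|N_R|^2\le\tau+2\Big(\frac{2\lambda\tau}p+1+\frac\tau p\Big)\le9\sigma^2,
\]
which proves (\ref{eq:missed}).

\smallskip
\textit{Step 2: Hidden blocks.}
Let $\epsilon=1/(8k-12)$. Independently of $(G,Z_0)$, draw a labeled partition $\mathcal P$ of $V$ into three large
parts $S_0,S_A,S_B$ and $2k$ \emph{blocks} $P_1,\dots,P_{2k}$. Every vertex independently joins each large part with
probability $1/4-\epsilon$ and each block with probability $\epsilon$. These probabilities sum to one. Define
\[
A=S_A\cup\bigcup_{j\le k}P_j,\qquad B=S_B\cup\bigcup_{j>k}P_j,\qquad R_j=S_0\cup P_j,\qquad
U_j=\begin{cases}S_A\cup P_j&\text{if }j\le k,\\ S_B\cup P_j&\text{if }j>k.\end{cases}
\]
Each $U_j$ has the distribution used in the definition of $\Phi$. The \emph{representative} $\xi_j$ of block $j$ is
the smallest vertex of $T\cap P_j\cap L_{R_j}$, or $\bot$ if this set is empty.

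Let $J\subseteq[2k]$, and let $Y$ be any random variable that determines $\Pi_{i-1}$, the sets $S_0$ and $P_j$ for
$j\in J$, and the neighborhoods of all vertices in these sets. Then $(Y,Z)$ determines the list
$\bigcup_{j\in J}L_{R_j}$, which has at most $2k^2D$ elements and contains the representatives of the blocks in $J$.
By (\ref{eq:list}) and (\ref{eq:Z}),
\begin{equation}\label{eq:reps}
\Ent\big((\xi_j)_{j\in J}\mid Y\big)\le3\tau+(\tau+1)\ln(2k^2D+1)\le\gamma\tau .
\end{equation}

\smallskip
\textit{Step 3: The two sides cannot both be unpredictable.}
Let $\omega$ consist of $\mathcal P$, $\Pi_{i-1}$, and the status of all pairs that lie neither inside $A$ nor
inside $B$. Once $\mathcal P$ and these pairs are fixed, the consistency condition of each vertex involves at most
one of $G[A]$ and $G[B]$. Hence $G[A]$ and $G[B]$ are independent given $\omega$. Write $\xi_A=(\xi_j)_{j\le k}$ and
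$\xi_B=(\xi_l)_{l>k}$. Applying (\ref{eq:reps}) twice,
\[
\Inf(\xi_A;\xi_B\mid\omega)\le\Inf(G[A];G[B]\mid\omega)+\Ent(\xi_A\mid\omega,G[A])+\Ent(\xi_B\mid\omega,G[B])
\le2\gamma\tau .
\]
For $j\le k<l$, let $X_{jl}=(\omega,\xi_1,\dots,\xi_{j-1},\xi_{k+1},\dots,\xi_{l-1})$. The chain rule gives
\begin{equation}\label{eq:chain}
\sum_{j\le k<l}\Inf(\xi_j;\xi_l\mid X_{jl})=\Inf(\xi_A;\xi_B\mid\omega)\le2\gamma\tau .
\end{equation}
Fix such a pair $(j,l)$. Call a vertex $w\in P_j$ \emph{light} if $\Pr[\xi_j=w\mid X_{jl}]\le1/M$, and \emph{heavy}
otherwise. Classify the vertices of $P_l$ in the same way, using $\xi_l$. Let $\mathcal L_{jl}$ be the event that
$\xi_j$ and $\xi_l$ are both light vertices.

The variable $X_{jl}$ determines all edges between $A$ and $B$. Condition on a value of $X_{jl}$ for which $A,B$
is mixing. Let $\nu$ be the conditional law of $(\xi_j,\xi_l)$, and let $\nu'$ be the product of its marginals. Define
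a function $h$ by $h=-\infty$ on adjacent pairs of vertices, $h=p$ on non-adjacent pairs of light vertices, and $h=0$
elsewhere. Since $T$ is independent, $\nu$ gives no mass to adjacent pairs, so $\Exp_\nu h=p\,\nu(\mathcal L_{jl})$.
The mixing property, applied to the two marginals restricted to the light vertices, yields
\[
\Exp_{\nu'}e^h\le1-\nu'(\mathcal L_{jl})+e^p\big((1-p)\,\nu'(\mathcal L_{jl})+\eta\big)\le1+2\eta .
\]
By Lemma~\ref{lem:dv} in the appendix, the mutual information under $\nu$ is at least
$p\,\nu(\mathcal L_{jl})-2\eta$. We average over $X_{jl}$, use Lemma~\ref{lem:global}(b) for the non-mixing values,
and sum over the $k^2$ pairs. With (\ref{eq:chain}), we obtain
\begin{equation}\label{eq:light}
\sum_{j\le k<l}\Pr[\mathcal L_{jl}]\le\frac{2\gamma\tau}p+k^2\Big(\frac{2\eta}p+n^{-2}\Big)\le\frac{2\gamma\tau}p+3 .
\end{equation}

\smallskip
\textit{Step 4: Lists computed from outside.}
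For $j\in[2k]$, let $\mathcal P_j$ be the partition obtained from $\mathcal P$ by merging the two parts that form
$U_j$. Define
\[
Y_j=\big(\mathcal P_j,\ G_{\co{U_j}},\ \Pi_{i-1},\ (\xi_{j'})_{j'\ne j}\big),\qquad
K_j=\Big\{w\in U_j:\ \Pr[w\in T\mid Y_j]\ge\frac1{k^2M}\Big\}.
\]
Since $|T|\le k$, we have $|K_j|\le k^3M$. For $j'\ne j$, the representative $\xi_{j'}$ depends on the partition
only through $S_0$ and $P_{j'}$. Thus $Y_j$, $K_j$ and $T$ are functions of $(G,Z_0,\mathcal P_j)$. Given
$(G,Z_0,\mathcal P_j)$, every vertex of $U_j$ belongs to $P_j$ independently with probability $4\epsilon$. This has
two consequences:
\begin{equation}\label{eq:hidden}
\Pr[w\in T\mid Y_j,P_j]=\Pr[w\in T\mid Y_j]\ \text{ for all }w,\qquad
\Exp|T\cap K_j\cap P_j|=4\epsilon\,\Exp|T\cap K_j| .
\end{equation}

Call block $j$ \emph{free} if $\xi_j\ne\bot$ and $\xi_j\notin K_j$. Let $f_A$ and $f_B$ be the numbers of free blocks
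in $A$ and in $B$. Fix $j\le k<l$. Since $U_j\subseteq A$, none of the pairs recorded in $\omega$ lies inside $U_j$,
and so $(Y_j,P_j)$ determines $X_{jl}$. It therefore determines the heavy vertices of $P_j$, of which there are at
most $M$. By (\ref{eq:hidden}), each heavy vertex outside $K_j$ belongs to $T$ with conditional probability less than
$1/(k^2M)$. Hence the probability that $j$ is free and $\xi_j$ is heavy is at most $k^{-2}$. The same argument applies
to $l$. Thus $j$ and $l$ are both free with probability at most $\Pr[\mathcal L_{jl}]+2k^{-2}$, and (\ref{eq:light})
gives $\Exp[f_Af_B]\le2\gamma\tau/p+5\le\sigma^2$. In particular,
\begin{equation}\label{eq:free}
\Exp\min\{f_A,f_B\}\le\sigma .
\end{equation}

\smallskip
\textit{Step 5: Some list $K_j$ contains a constant fraction of $T$.}
Let $a_A$ and $a_B$ be the numbers of blocks in $A$ and in $B$ that meet $T$. Condition on $G$, and let $s=|T|\le k$.
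As $\epsilon s\le1/4$ and $k\epsilon\ge1/8$, both numbers have mean
$k(1-(1-\epsilon)^s)\ge\frac78k\epsilon s\ge s/10$. Each is a function of $s$ independent labels and changes by at
most one when one label changes, so its variance is at most $s$ by the Efron--Stein inequality. Using
$2\min\{a_A,a_B\}=a_A+a_B-|a_A-a_B|$ and then averaging over $G$, we get
\begin{equation}\label{eq:occupied}
\Exp\min\{a_A,a_B\}\ge\Exp\big[\,|T|/10-\sqrt{|T|}\,\big]\ge\tau/10-\sigma .
\end{equation}
Suppose that $P_j$ meets $T$. If $\xi_j=\bot$, then $P_j$ meets $N_{R_j}$. Otherwise, block $j$ is free or $P_j$ meets
$T\cap K_j$. Therefore
\begin{equation}\label{eq:cases}
\min\{a_A,a_B\}\le\min\{f_A,f_B\}+\sum_{j=1}^{2k}|N_{R_j}\cap P_j|+\sum_{j=1}^{2k}|T\cap K_j\cap P_j| .
\end{equation}
The set $N_{R_j}$ is a function of $(G,Z_0,R_j)$, and given these variables, every vertex of $R_j$ belongs to $P_j$
with probability $4\epsilon$. By (\ref{eq:missed}), $\Exp|N_{R_j}\cap P_j|\le4\epsilon\cdot3\sigma$. We take
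expectations in (\ref{eq:cases}) and use (\ref{eq:hidden}), (\ref{eq:free}), (\ref{eq:occupied}) and $8k\epsilon\le2$:
\[
\tau/10-\sigma\le\sigma+6\sigma+2\max_j\Exp|T\cap K_j| .
\]
As $8\sigma\le\tau/20$, there is an index $j$ such that $T'=T\cap K_j$ satisfies $\Exp|T'|\ge\tau/40$.

To describe $T'$, we first give the representatives of the other blocks and then the positions in $K_j$. The part
$S_0$ and all other blocks lie outside $U_j$, so (\ref{eq:reps}) applies with $J=[2k]\setminus\{j\}$. Together with
(\ref{eq:list}),
\[
\Ent(T'\mid\mathcal P_j,G_{\co{U_j}},\Pi_{i-1})\le\gamma\tau+\Ent(T'\mid Y_j)
\le\gamma\tau+(\tau+1)\ln(k^3M+1)\le2\gamma\tau .
\]
Finally, $(Z_0,\mathcal P_j)$ is independent of $G$. For each of its values, $T'$ is a function of $G$ alone, and hence
a selection contained in $T\cap U_j$. Averaging over these values gives
\[
\Phi_{i-1}(T)\ge\Exp|T'|-\frac1\lambda\Ent(T'\mid Z_0,\mathcal P_j,G_{\co{U_j}},\Pi_{i-1})
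\ge\frac\tau{40}-\frac{2\gamma\tau}{160\gamma}=\frac\tau{80},
\]
as claimed. \qed
\end{proof}

\begin{theorem}\label{thm:det}
A deterministic protocol with bandwidth $b$ and $1\le r\le\ln n$ rounds outputs an MIS of $G\sim G(n,1/\ln n)$ with
probability at most
\[
\Order\Big(\frac{r\ln(b\ln n)}{\ln n}\Big)+o(1).
\]
\end{theorem}
\begin{proof}
Let $C_0$ consist of the $k$ smallest vertices of the output if the output is an independent set with at least $k$
vertices, and let $C_0=\emptyset$ otherwise. By Lemma~\ref{lem:global}(a), the success probability is at most
$\Exp|C_0|/k+o(1)$. Lemma~\ref{lem:basic}(b) gives $\Phi_0(C_0)\le t$. Applying Lemma~\ref{lem:round} for
$i=1,\dots,r$, we obtain a selection $C_r\subseteq C_0$ with
\[
\Phi_r(C_r)\le t\qquad\text{and}\qquad\Exp|C_r|\ge\Exp|C_0|-80rt .
\]
The output is determined by $\Pi_r$. Hence, for every $U$, inequality (\ref{eq:list}) shows that
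$\Ent(C_r\cap U\mid\Pi_r)\le(\Exp|C_r\cap U|+1)\ln(k+1)$. Since $\ln(k+1)\le\lambda/2$, we have
$\phi_r(C_r,U)\ge(\Exp|C_r\cap U|-1)/2$. Averaging over $U$ gives $t\ge\Exp|C_r|/8-1/2$, so $\Exp|C_r|\le12t$.
We conclude that $\Exp|C_0|\le(80r+12)t$. The theorem follows because $t/k=\Order(\ln(b\ln n)/\ln n)$. \qed
\end{proof}

\textit{Randomized Protocols.}
Theorem~\ref{thm:det} concerns a single input distribution, so it carries over to randomized protocols.

\begin{theorem}\label{thm:rand}
For every constant $\delta>0$, there is a constant $c>0$ such that the following holds for all sufficiently large $n$.
If a randomized $r$-round protocol with bandwidth $b$ finds an MIS of every $n$-vertex graph with probability at
least $\delta$, then
\[
r\ge\frac{c\ln n}{\ln(b\ln n)},\qquad\text{or equivalently,}\qquad b\ge\frac{n^{c/r}}{\ln n}.
\]
\end{theorem}
\begin{proof}
We take $c\le1$, so there is nothing to prove if $r>\ln n$. Otherwise, some setting of all coins yields a deterministic
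protocol that succeeds on $G(n,1/\ln n)$ with probability at least $\delta$, and Theorem~\ref{thm:det} applies. \qed
\end{proof}

\begin{corollary}\label{cor:polylog}
Every randomized MIS algorithm with constant success probability in the broadcast congested clique with
polylogarithmic bandwidth takes $\Omega(\log n/\log\log n)$ rounds.
\end{corollary}

In view of \cite{ggkmr18}, MIS thus separates the broadcast and the unicast congested clique exponentially. It also
separates worst-case from average bandwidth. The worst-case bound enters our proof in Lemma~\ref{lem:cert}, where
\emph{every} set $W$ must have at most $2^{rb|W|}$ possible message sequences.

\section{Upper Bound}\label{sec:ub}
\begin{algorithm}[H]\caption{Sampled greedy MIS in $r$ rounds\label{alg:ub}}
\begin{algorithmic}[1]
\STATE $W_1\gets V$
\FOR{$j=1,\dots,r$}
\STATE using public coins, put each $v\in W_j$ into $S_j$ independently with probability
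$q_j=\min\{1,4n^{j/r-1}\ln n\}$
\STATE every $v\in W_j$ broadcasts its neighbors in $S_j$
\STATE $I_j\gets$ greedy MIS of $G[S_j]$, scanning the vertices in increasing order
\STATE $W_{j+1}\gets$ the vertices of $W_j$ that are neither in $I_j$ nor adjacent to $I_j$
\ENDFOR
\RETURN $I_1\cup\dots\cup I_r$
\end{algorithmic}
\end{algorithm}

Algorithm~\ref{alg:ub} shows that Theorem~\ref{thm:rand} is tight. After round $j$, the sets $I_j$ and $W_{j+1}$ can
be computed from the blackboard and the public coins. Since $q_r=1$, the set $W_{r+1}$ is empty and the output is an
MIS. The message lengths are controlled by the following known degree reduction property \cite{acgmw15,ggkmr18}.

\begin{lemma}\label{lem:degree}
For each $j\in[r]$, with probability at least $1-n^{-3}$, the graph $G[W_{j+1}]$ has maximum degree at most
$n^{1-j/r}$.
\end{lemma}
\begin{proof}
If $q_j=1$, then $W_{j+1}$ is empty. Otherwise, scan $W_j$ in increasing order and reveal the coin of a vertex when it
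is reached. Call the vertex \emph{eligible} if none of its neighbors has joined $I_j$ by then. An eligible vertex joins
$I_j$ with probability $q_j$, and all vertices of $W_{j+1}$ were eligible. If $v\in W_{j+1}$ has more than
$d=n^{1-j/r}$ neighbors in $W_{j+1}$, then its first $\lceil d\rceil$ eligible neighbors all failed to join. This has
probability at most $(1-q_j)^d\le n^{-4}$. A union bound over $v$ completes the proof. \qed
\end{proof}

\begin{theorem}\label{thm:ub}
For $1\le r\le\ln n$, there is an $r$-round public-coin protocol with bandwidth $\Order(n^{1/r}\log^2n)$ that finds an
MIS with probability at least $1-1/n$. Consequently, for $\log^3n\le b\le n$, the randomized round complexity of MIS at
bandwidth $b$ is $\Theta(\log n/\log b)$.
\end{theorem}
\begin{proof}
Suppose that $G[W_j]$ has maximum degree at most $n^{1-(j-1)/r}$, which is trivial for $j=1$. Then a vertex of $W_j$ has
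at most $4n^{1/r}\ln n$ neighbors in $S_j$ in expectation. By a Chernoff bound, it has more than $24n^{1/r}\ln n$ such
neighbors with probability at most $n^{-4}$. A vertex whose list is longer than this sends a failure symbol instead.
By Lemma~\ref{lem:degree} and a union bound, a failure occurs with probability at most $2rn^{-3}\le1/n$.

For $\log^3n\le b\le n$, take $r=\lceil4\ln n/\ln b\rceil$. The bandwidth is then $\Order(b^{1/4}\cdot b^{2/3})$, which is
at most $b$ for large $n$. The matching lower bound is Theorem~\ref{thm:rand}, since $\ln(b\ln n)=\Order(\ln b)$ in this
range. \qed
\end{proof}

\begin{thebibliography}{99}
\bibitem{acgmw15} Ahn, K.J., Cormode, G., Guha, S., McGregor, A., Wirth, A.: Correlation clustering in data streams.
In: ICML (2015)
\bibitem{agm12} Ahn, K.J., Guha, S., McGregor, A.: Analyzing graph structure via linear measurements. In: SODA (2012)
\bibitem{anrw15} Alon, N., Nisan, N., Raz, R., Weinstein, O.: Welfare maximization with limited interaction.
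In: FOCS (2015)
\bibitem{ako20} Assadi, S., Kol, G., Oshman, R.: Lower bounds for distributed sketching of maximal matchings and maximal
independent sets. In: PODC (2020)
\bibitem{akz22} Assadi, S., Kol, G., Zhang, Z.: Rounds vs communication tradeoffs for maximal independent sets.
In: FOCS (2022). arXiv:2209.09049
\bibitem{akns24} Assadi, S., Konrad, C., Naidu, K.K., Sundaresan, J.: $O(\log\log n)$ passes is optimal for
semi-streaming maximal independent set. In: STOC (2024)
\bibitem{bo17} Braverman, M., Oshman, R.: A rounds vs.\ communication tradeoff for multi-party set disjointness.
In: FOCS (2017)
\bibitem{cg19} Chen, L., Grossman, O.: Broadcast congested clique: planted cliques and pseudorandom generators.
In: PODC (2019)
\bibitem{dko14} Drucker, A., Kuhn, F., Oshman, R.: On the power of the congested clique model. In: PODC (2014)
\bibitem{fgnrt20} Feige, U., Gamarnik, D., Neeman, J., R\'acz, M.Z., Tetali, P.: Finding cliques using few probes.
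Random Structures \& Algorithms (2020). arXiv:1809.06950
\bibitem{ggkmr18} Ghaffari, M., Gouleakis, T., Konrad, C., Mitrovi\'c, S., Rubinfeld, R.: Improved massively parallel
computation algorithms for MIS, matching, and vertex cover. In: PODC (2018)
\bibitem{gpw17} G\"o\"os, M., Pitassi, T., Watson, T.: Query-to-communication lifting for BPP. In: FOCS (2017)
\bibitem{ks26} Khoury, S., Schild, A.: No truly sublogarithmic-round algorithm for distributed MIS in the LOCAL model.
arXiv:2610.18215 (2026)
\bibitem{kw82} Kleitman, D.J., Winston, K.J.: On the number of graphs without 4-cycles. Discrete Mathematics 41 (1982)
\bibitem{k15} Konrad, C.: Maximum matching in turnstile streams. In: ESA (2015). arXiv:1505.01460
\bibitem{l86} Luby, M.: A simple parallel algorithm for the maximal independent set problem.
SIAM Journal on Computing 15 (1986)
\bibitem{rt12} Raghavendra, P., Tan, N.: Approximating CSPs with global cardinality constraints using SDP hierarchies.
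In: SODA (2012)
\end{thebibliography}

\appendix

\section{Auxiliary Lemma}
The following is the easy direction of the Donsker--Varadhan formula.

\begin{lemma}\label{lem:dv}
Let $(\xi,\zeta)$ have law $\nu$ on a finite product set, and let $\nu'$ be the product of its marginals. Every function
$h$ with values in $[-\infty,\infty)$ that is finite on the support of $\nu$ satisfies
$\Inf(\xi;\zeta)\ge\Exp_\nu h-\ln\Exp_{\nu'}e^h$.
\end{lemma}
\begin{proof}
By Jensen's inequality,
$\Exp_\nu h-\Inf(\xi;\zeta)=\Exp_\nu\ln(e^h\nu'/\nu)\le\ln\Exp_\nu(e^h\nu'/\nu)\le\ln\Exp_{\nu'}e^h$. \qed
\end{proof}

\section{Missing Proof of Lemma~\ref{lem:global}}
\begin{proof}
(a) An MIS with at most $k$ vertices is contained in a dominating set with exactly $k$ vertices. Fix a set of $k$
vertices. Every other vertex independently has no neighbor in it with probability
$(1-p)^k\ge e^{-1.2pk}\ge n^{-0.6}$. Hence a dominating set of size $k$ exists with probability at most
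$n^k\exp(-(n-k)n^{-0.6})=o(1)$.

(b) The expression $\sum_{u,w}f(u)g(w)(\mathbf 1_{uw\in E(G)}-p)$ is bilinear, so it attains its minimum at extreme
points of the two polytopes of admissible functions. Since $M$ is an integer, these are the functions
$f=\mathbf 1_X/M$ and $g=\mathbf 1_Y/M$ with $X\subseteq A$, $Y\subseteq B$ and $|X|,|Y|\le M$. It thus suffices that every
such pair $X,Y$ is joined by at least $p|X||Y|-\eta M^2$ edges. By Hoeffding's inequality, a given pair fails with
probability at most $\exp(-2\eta^2M^2)\le n^{-6M}$. There are at most $(n+1)^{2M}$ pairs, and
$(n+1)^{2M}n^{-6M}\le n^{-2}$. \qed
\end{proof}

\end{document}
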